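\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm,a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exam}{Example}[section]
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title{Effective Counting in Free Burnside Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $B(m,n)$ be the free Burnside group of rank $m\ge2$ and odd exponent $n$, with the word metric of its free generators, and let $q=2m-1$. Given $\varepsilon>0$, suppose that $n$ is large enough. We prove that the sphere of radius $k$ has $C\lambda^k+O(q^{\varepsilon k})$ elements. In particular, $B(m,n)$ has purely exponential growth. We also find the leading term of $q-\lambda$, and we show that the number of conjugacy classes of length $k$ is $\lambda^k/k+O(q^{(1/2+\varepsilon)k})$. The proofs rest on a \emph{weighted spectral gap} for a countable chain which codes the normal forms of the group.
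\end{abstract}

\section{Introduction}

Let $G$ be a group with a finite generating set. Denote by $\sigma(k)$ the number of elements of length $k$, and by $c(k)$ the number of conjugacy classes whose shortest elements have length $k$. By submultiplicativity, the growth rate $\lambda=\lim\sigma(k)^{1/k}$ exists and $\sigma(k)\ge\lambda^k$. A basic problem on the growth of groups is to go beyond the rate: how do $\sigma(k)$ and $c(k)$ compare with $\lambda^k$? When $\lambda>1$ and $\sigma(k)=O(\lambda^k)$, the growth is called \emph{purely exponential}.

Much is known in the presence of negative curvature. A non-elementary hyperbolic group has a rational growth series (\cite{Ca}) and purely exponential growth (\cite{Co}), and it has about $\lambda^k/k$ conjugacy classes of length at most $k$, up to bounded factors (\cite{CK}, \cite{AC}). Yang proved purely exponential growth for non-elementary groups with a contracting element (\cite{Ya}), and Gekhtman and Yang counted conjugacy classes in that setting (\cite{GY}). All these groups contain elements of infinite order, and the methods do not apply to torsion groups.

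This paper deals with the free Burnside group $B(m,n)=F_m/F_m^n$ and its free generators, where $m\ge2$ and $n$ is large and odd. Put $q=2m-1$. Adian proved that $B(m,n)$ has exponential growth (\cite{Ad}). Coulon proved that $\lambda\to q$ as $n\to\infty$, with quantitative lower bounds, as a case of a theorem on periodic quotients of hyperbolic groups (\cite{Cou}). Lower bounds which are uniform in the generating set follow from the work of Osin (\cite{Os}) and of Coulon and Steenbock (\cite{CS}). These results concern the exponential rate only. As far as we know, it has been open whether any infinite free Burnside group has purely exponential growth. We answer this question, and we obtain an asymptotic formula whose error term has an arbitrarily small exponent.

The method comes from Kwon's work on effective counting in trees (\cite{Kw}). He codes geodesics by a countable Markov chain and assumes a drift inequality of Foster--Lyapunov type, which he calls the \emph{weighted spectral gap} (WSG) property. A renewal equation then shows that the generating function has a single simple pole in a larger disc. In an infinite torsion group no closed path of a chain can spell a geodesic, since the powers of its label would be geodesic too. We therefore let the transitions record how a word \emph{fails} to be a normal form, and we count paths with signs. The drift inequality takes the following form.

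\begin{defn}\label{def:chain}
Let $\A=\{a_1^{\pm1},\dots,a_m^{\pm1}\}$. A \emph{language} is a set $L$ of freely reduced words over $\A$ which contains $\A$ and all factors of its own words. For nonempty $s,t\in L$, we write $s\to t$ if $st$ is freely reduced, $st\notin L$, and $st'\in L$ for every proper prefix $t'$ of $t$.
\end{defn}

\begin{defn}\label{def:wsg}
Let $0<r<1$ and $\omega(s)=r^{-(|s|-1)/2}$. A language $L$ has the \emph{WSG property with} $(r,\rho)$ if every nonempty $s\in L$ satisfies
\begin{equation}\label{wsg}
\sum_{t\colon s\to t}r^{|t|}\,\omega(t)\,\omega(s)^{-1}\le\rho .
\end{equation}
\end{defn}

We show that the normal forms of $B(m,n)$ have this property with $r$ close to $1$ and $\rho$ close to $0$. This leads to the main theorem.

\begin{thm}\label{main}
For every $0<\varepsilon<1$ there is $n_0$ with the following property. Let $m\ge2$, let $n\ge n_0$ be odd, and let $\lambda$ be the growth rate of $B(m,n)$ with respect to its free generators.
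\begin{enumerate}[(1)]
\item There is $C>0$ such that for all $k\ge0$,
$$|\sigma(k)-C\lambda^k|\le 3q^{\varepsilon k}.$$
\item The growth rate satisfies
$$\left|\lambda-q+(q-1)q^{-(n-1)/2}\right|\le q^{-(1-\varepsilon)n}.$$
\item As $k\to\infty$,
$$c(k)=\frac{\lambda^k}{k}+O\big(q^{(1/2+\varepsilon)k}\big).$$
\end{enumerate}
\end{thm}

The main geometric step is Proposition \ref{few}. It says that the minimal words which are not normal forms have an arbitrarily small exponential growth rate. To prove it, we show that a geodesic which runs beside another one without sharing an edge is almost covered by nearly periodic segments. The facts about Burnside groups that we need are due to Ol'shanskii and are listed in Theorem \ref{olsh}.

\begin{exam}\label{freeprod}
Let $n=2h+1\ge3$ and let $L_0$ consist of the reduced words with no factor $a^{h+1}$, $a\in\A$. These are the normal forms of the free product of $m$ cyclic groups of order $n$. We have $a\to a^h\to a$. The factor $r^{|t|}$ is small for the first transition but not for the second, and the weight $\omega$ spreads the gain evenly over the two. The growth series $S_0$ of the free product satisfies $1/S_0=m/f-(m-1)$ with $f=1+2z+\dots+2z^h$, so
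$$S_0(z)=\frac{1+z-2z^{h+1}}{1-qz+(q-1)z^{h+1}}.$$
\end{exam}

\begin{exam}
Bounded exponent and exponential growth do not imply purely exponential growth. Give $B(m,n)\times B(m,n)$ the union of the two generating sets. Its growth series is the square of that of $B(m,n)$, so its spheres have size asymptotic to $C^2k\lambda^k$.
\end{exam}

Theorem \ref{main} has the following consequences.

\begin{coro}\label{cor}
Let $m\ge2$ and let $n$ be odd and large enough. Then $B(m,n)$ has purely exponential growth, the ratio $\sigma(k+1)/\sigma(k)$ converges to $\lambda$, and $\lambda$ is a computable real number. The conjugacy growth series $\sum c(k)z^k$ is transcendental.
\end{coro}

We do not treat even exponents or other generating sets, and we do not decide whether $\sum\sigma(k)z^k$ is rational.

The relation $s\to t$ is the one behind Anick's chains (\cite{An}), and the signed count is akin to the cluster method of Goulden and Jackson (\cite{GJ}). For languages with few forbidden words, bounds of the form $O(\lambda^k)$ were proved by Pavlov (\cite{Pa}) and by Bui and Rosenfeld (\cite{BR}). The latter authors also count circular words.

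The plan is as follows. Section 2 recalls normal forms and diagrams over $B(m,n)$. Section 3 studies the chain of Definition \ref{def:chain} and derives counting estimates from the WSG property. Section 4 proves that $B(m,n)$ has this property. Section 5 contains the proofs of Theorem \ref{main} and Corollary \ref{cor}.

\section{Notation and preliminaries}

\subsection{Normal forms and obstructions}

From now on $G=B(m,n)$ and $n=2h+1$. For words, $v=w$ means equality letter by letter, and $v=_Gw$ means equality in $G$. We write $d$ for the metric of the Cayley graph. A path $U$ has length $|U|$, initial vertex $U^-$ and terminal vertex $U^+$. The subsegment of a given geodesic between two of its vertices is written $[\,\cdot\,,\cdot\,]$.

Fix an order on $\A$. The \emph{normal form} of an element of $G$ is the lexicographically first among its shortest representatives. Let $L_G$ be the set of normal forms. Every factor of a normal form is a normal form, and $L_G$ has $\sigma(k)$ words of length $k$.

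An \emph{obstruction} is a freely reduced word which is not in $L_G$ but whose proper factors are all in $L_G$. Let $\F$ be the set of obstructions. For any set $\F'$ of reduced words, let $L(\F')$ be the set of reduced words with no factor in $\F'$. Then $L_G=L(\F)$.

\subsection{Diagrams over free Burnside groups}

For large odd $n$, Ol'shanskii constructs a presentation of $G$ whose relators are words $A^n$ (\cite[\S\S18--19]{Ol}). The \emph{rank} of the relator $A^n$ is $|A|$, and the relators of rank one are $a_1^n,\dots,a_m^n$. A word which is trivial in $G$ labels the contour of a reduced disc diagram over this presentation. Two words which are nontrivial and conjugate in $G$ label the contours of a reduced annular diagram (\cite[\S13]{Ol}).

By a \emph{cell} we mean a cell of positive rank. The auxiliary $0$-edges of \cite{Ol} do not count towards lengths. A \emph{contiguity subdiagram} of a cell $\pi$ to a section $Z$ of the contour is a certain disc subdiagram which does not contain $\pi$ (\cite[\S14]{Ol}). Its contour has the form $p\,e\,p'u$, where $e$ is an arc of $\partial\pi$ and $u$ is a subpath of $Z$. The paths $p$ and $p'$ are its \emph{side arcs}.

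\begin{thm}[\cite{Ol}]\label{olsh}
For every $\kappa>0$ the following statements hold for all sufficiently large odd $n$, all $m\ge2$ and every reduced diagram $\Delta$.
\begin{enumerate}[(a)]
\item A contiguity subdiagram of a cell $\pi$, with contour $p\,e\,p'u$, satisfies $|p|,|p'|\le\kappa|\partial\pi|$ and $(1-\kappa)|e|\le|p|+|u|+|p'|$.
\item Suppose that $\Delta$ is a disc diagram with at least one cell, and that its contour is divided into at most four sections. Then some cell $\pi$ has pairwise disjoint contiguity subdiagrams to these sections, at most one for each section, whose arcs on $\partial\pi$ have total length greater than $(1-\kappa)|\partial\pi|$.
\item If $\Delta$ is a disc diagram, then $(1-\kappa)|\partial\pi|<|\partial\Delta|$ for each of its cells $\pi$.
\item If $\Delta$ is annular and the labels of its contours $Z,Z'$ are nontrivial in $G$, then $Z$ and $Z'$ are joined by a path of length at most $\kappa(|Z|+|Z'|)$.
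\end{enumerate}
\end{thm}

In the language of \cite{Ol}, reduced diagrams are A-maps by Lemma 19.4. Part (a) is then Lemma 15.3 together with Lemma 15.1 and Theorem 17.1. Parts (b), (c) and (d) are Corollary 16.1, Corollary 17.1 and Lemma 17.1. Our $\kappa$ is an upper bound for the parameters $\beta,\gamma,\zeta$ of \cite[\S15]{Ol}, which may be taken arbitrarily small when $n$ is large.

Throughout, $0<\eta\le10^{-3}$ is a constant, to be chosen in Section 4. We assume that $n\ge1/\eta$ and that Theorem \ref{olsh} holds with $\kappa=\eta/10$.

\begin{lem}\label{short}
The obstructions of length at most $(1-\eta)n$ are exactly the words $a^{h+1}$ with $a\in\A$. In particular, every obstruction is longer than $n/2$.
\end{lem}

\begin{proof}
Let $w$ be an obstruction with $|w|\le(1-\eta)n$, and let $v$ be its normal form. By Theorem \ref{olsh}(c), each cell in a reduced diagram for $wv^{-1}$ has perimeter less than $2n$, and hence has rank one. So $w$ and $v$ are equal in the free product of Example \ref{freeprod}. Since $a^{h+1}=_Ga^{-h}$, no word $a^{h+1}$ is in $L_G$, and so $v\in L_0$. As $w\ne v$, it follows that $w\notin L_0$. Thus $w$ contains some $a^{h+1}$, and $w=a^{h+1}$ by minimality.

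Conversely, $a^{h+1}$ contains an obstruction. By what we have just shown, that obstruction is $a^{h+1}$ itself.
\end{proof}

\subsection{Geodesic quadrangles}

We now restate parts (a) and (b) of Theorem \ref{olsh} in the Cayley graph.

\begin{defn}\label{np}
A geodesic segment of length $\ell$ is \emph{nearly periodic} if $\ell\ge n/5$ and its label is equal in $G$ to a word $bPb'$, where $|b|,|b'|\le5\eta\ell$, $|P|\le5\ell$, and $P$ is a prefix of a power of a word of length at most $5\eta\ell$.
\end{defn}

\begin{lem}\label{quad}
Let $Z_1Z_2Z_3Z_4$ be a closed path made of four geodesics, possibly of length zero, whose label is not freely trivial. Then there are a number $N\ge n$, a set $I\subset\{1,2,3,4\}$ and subsegments $u_i$ of $Z_i$ for $i\in I$ such that:
\begin{enumerate}[(a)]
\item $\sum_{i\in I}|u_i|\ge(1-\eta)N$, and $|u_i|\le0.51N$ for each $i\in I$;
\item $d(u_i^+,u_j^-)\le\eta N$ whenever $j$ follows $i$ in the cyclic order of $I$;
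\item $u_i$ is nearly periodic whenever $|u_i|\ge N/5$.
\end{enumerate}
\end{lem}

\begin{proof}
A reduced diagram for the closed path has at least one cell. Take $\pi$ as in Theorem \ref{olsh}(b) and put $N=|\partial\pi|$. Let $p_ie_ip_i'u_i$, $i\in I$, be the contours of the contiguity subdiagrams. Since the label of $u_i$ is geodesic, Theorem \ref{olsh}(a) gives
$$(1-\kappa)|e_i|-2\kappa N\le|u_i|\le|e_i|+2\kappa N.$$
Summing over $I$, we get $(1-\eta)N\le\sum|u_i|\le(1+\eta)N$.

The subdiagrams are disjoint, so they occur in the same cyclic order around $\pi$ as along the contour. Hence $u_i^+$ is joined to the next $u_j^-$ by two side arcs and an arc of $\partial\pi$ lying outside all the arcs $e_l$. This path has length at most $3\kappa N$, which proves (b). By (b) and the triangle inequality, $|u_i|\le\sum_{j\ne i}|u_j|+4\eta N$. Thus $2|u_i|\le(1+5\eta)N$, and (a) follows.

Finally, the label of $u_i$ is equal in $G$ to $bPb'$, where $|b|,|b'|\le\kappa N$ and $P$ is a prefix of the $n$th power of a word of length $N/n\le\eta N$. If $N\le5|u_i|$, these are the conditions of Definition \ref{np}.
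\end{proof}

\section{Turning a language into a countable chain}

This section does not involve the group. We fix $r$ and $\rho$ with
\begin{equation}\label{adm}
\frac2q<r<1,\qquad 0\le\rho\le\frac{(1-r)^2}{800m}.
\end{equation}
Every language in this section is assumed to have the WSG property with $(r,\rho)$.

\subsection{The renewal equation}

Let $L$ be such a language, let $\sigma_L(k)$ be the number of its words of length $k$, and let $\mathcal S$ be the set of its nonempty words. For $s\in\mathcal S$, write $\bar s$ for the inverse of the last letter of $s$. For $|z|<1/q$ put
$$S(z)=\sum_{y\in L}z^{|y|},\qquad S_s(z)=\sum_{y\colon sy\in L}z^{|y|}.$$
Suppose that $y\in L$ and $sy\notin L$, and let $t$ be the shortest prefix of $y$ with $st\notin L$. Then either $t=\bar s$ or $s\to t$. Therefore, for each $s\in\mathcal S$,
\begin{equation}\label{partition}
L=\{y\colon sy\in L\}\ \sqcup\bigsqcup_{t=\bar s\ \text{or}\ s\to t}\{y\in L\colon y\text{ begins with }t\}.
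\end{equation}

Let $\mathcal B$ be the Banach space of functions $\varphi\colon\mathcal S\to\mathbb C$ with finite norm $\|\varphi\|=\sup|\varphi(s)|/\omega(s)$. We have $\omega\ge1$, with equality on letters, so $\mathcal B$ contains the bounded functions. Define $K(z)=K_0(z)+K_1(z)$ by
$$(K_0(z)\varphi)(s)=z\varphi(\bar s),\qquad (K_1(z)\varphi)(s)=\sum_{t\colon s\to t}z^{|t|}\varphi(t).$$
For $|z|<r$ we have $\|K_0(z)\|\le r$, and $\|K_1(z)\|\le\rho$ by \eqref{wsg}. The coefficient of $z^j$ in $K_1$ has norm at most $\rho r^{-j}$, so $K$ is holomorphic in this disc. Since $\rho\le(1-r)/2$, the operator $I+K(z)$ has an inverse of norm at most $2/(1-r)$. We set
$$g_z=(I+K(z))^{-1}\mathbf 1\in\mathcal B .$$

\begin{prop}\label{renewal}
Define a holomorphic function $R$ on $|z|<r$ by
\begin{equation}\label{defR}
(1+z)\Big(1-z\sum_{a\in\A}g_z(a)\Big)=1-qz+R(z).
\end{equation}
Then $|R|\le1/100$, and for $|z|<1/q$ we have
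$$S(z)=\frac{1+z}{1-qz+R(z)}.$$
\end{prop}

\begin{proof}
For $|z|<1/q$ the function $s\mapsto S_s(z)$ is bounded by $S(|z|)$. By \eqref{partition}, its image under $I+K(z)$ is $S(z)\mathbf 1$. Hence $S_s(z)=S(z)g_z(s)$. Substituting this in $S=1+z\sum_{a\in\A}S_a$ gives the formula for $S$.

The constant function $g^0=1/(1+z)$ solves $(I+K_0)g^0=\mathbf 1$. Thus $g_z-g^0=-(I+K)^{-1}K_1g^0$, which has norm at most $2\rho/(1-r)^2$. Since
$$R(z)=-z(1+z)\sum_{a\in\A}\big(g_z(a)-g^0\big),$$
we obtain $|R|\le8m\rho/(1-r)^2\le1/100$.
\end{proof}

\subsection{The dominant pole}

\begin{prop}\label{pole}
The function $1-qz+R(z)$ has exactly one zero $1/\lambda_L$ in $|z|<r$. It is simple, and $q/1.01\le\lambda_L\le q$. There is $C_L>0$ such that
$$|\sigma_L(k)-C_L\lambda_L^k|\le3r^{-k}\qquad(k\ge0).$$
\end{prop}

\begin{proof}
Let $2/q\le r'<r$. On the circle $|z|=r'$ we have $|1-qz|\ge1$. By Rouch\'e's theorem there is exactly one zero $z_0$ inside it, counted with multiplicity. This zero is real because $R$ has real coefficients, and $|1-qz_0|\le1/100$. Cauchy's estimate gives
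\begin{equation}\label{deriv}
|R'(z)|\le q/99\qquad\text{for }|z|\le1.01/q .
\end{equation}
Put $\lambda_L=1/z_0$ and $C_L=(\lambda_L+1)/(q-R'(z_0))>0$. The residue theorem, applied to the meromorphic continuation of $S$, yields
$$\frac1{2\pi i}\oint_{|z|=r'}\frac{S(z)}{z^{k+1}}\,dz=\sigma_L(k)-C_L\lambda_L^k .$$
On the circle, $|S|\le2/0.99<3$. Letting $r'\to r$ gives the estimate. Finally, $\lambda_L\le q$ because $L$ consists of reduced words.
\end{proof}

\begin{lem}\label{compare}
If $L$ and $\widetilde L$ have the same words of length at most $j$, then
$$|\lambda_L-\lambda_{\widetilde L}|\le q(\lambda_Lr)^{-j}.$$
\end{lem}

\begin{proof}
The two generating functions agree up to degree $j$, so the same is true of the functions $R$ and $\widetilde R$. By the Schwarz lemma, $|R(z)-\widetilde R(z)|\le\frac1{50}(|z|/r)^j$. The two zeros satisfy
$$q(z_0-\tilde z_0)=\big(R(z_0)-\widetilde R(z_0)\big)+\big(\widetilde R(z_0)-\widetilde R(\tilde z_0)\big).$$
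Using \eqref{deriv} for the last term, we get $q|z_0-\tilde z_0|\le(\lambda_Lr)^{-j}$. It remains to note that $|\lambda_L-\lambda_{\widetilde L}|\le q^2|z_0-\tilde z_0|$.
\end{proof}

\subsection{Cyclic words}

\begin{prop}\label{trace}
Let $k\ge2$ and $L=L(\F')$, where the words of $\F'$ have lengths between $2$ and $k$ and none is a factor of another. Let $T$ be the number of words $w$ of length $k$ with $ww\in L$. Then
$$|T-\lambda_L^k|\le(1+2m+k|\F'|)\,r^{-k}.$$
\end{prop}

\begin{proof}
We use the automaton of Aho and Corasick (\cite{AhC}). Let $Q\subset L$ consist of the empty word $\emptyset$, the letters, and the proper prefixes of words in $\F'$. For $s\in L$, let $[s]$ be the longest suffix of $s$ which lies in $Q$. For every word $y$, we have $sy\in L$ if and only if $[s]y\in L$, and in that case $[sy]=[[s]y]$. If moreover $|y|\ge k$, then $[sy]=[y]$.

Let $M$ be the matrix indexed by $Q$ whose $(p,p')$ entry is the number of letters $a$ with $pa\in L$ and $[pa]=p'$. The trace of $M^k$ counts the pairs $(p,w)$ with $|w|=k$, $pw\in L$ and $[pw]=p$. These conditions say that $p=[w]$ and $ww\in L$. Hence $T=\operatorname{tr}M^k$.

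Suppose that $M\varphi=z^{-1}\varphi$ with $\varphi\ne0$ and $0<|z|<r$. Extend $\varphi$ to a bounded function on $L$ by $\varphi(s)=\varphi([s])$. Iterating the eigenvalue equation gives
$$\varphi(s)=z^k\sum_{|y|=k,\ sy\in L}\varphi(y),\qquad z^{|t|}\varphi(t)=z^k\sum_{\substack{y\in L,\ |y|=k\\ y\text{ begins with }t}}\varphi(y)$$
for $s,t\in L$ with $|t|\le k$. If $s\to t$, then $t$ is a proper suffix of a word of $\F'$, so $|t|<k$. Therefore \eqref{partition} shows that $(I+K(z))\varphi=\varphi(\emptyset)\mathbf 1$ on $\mathcal S$. So $\varphi=\varphi(\emptyset)g_z$ on $\mathcal S$. In particular $\varphi(\emptyset)\ne0$, and the eigenspace has dimension one. The equation $\varphi(\emptyset)=z\sum_{a}\varphi(a)$ shows that \eqref{defR} vanishes at $z$. Hence $z=1/\lambda_L$.

The largest row sum of $M^j$ is $\sigma_L(j)$, which is asymptotic to $C_L\lambda_L^j$. Thus $\lambda_L$ is an eigenvalue of $M$ and has no nontrivial Jordan block. It is therefore algebraically simple, and all other eigenvalues have modulus at most $1/r$. Since $|Q|\le1+2m+k|\F'|$, the estimate follows.
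\end{proof}

\section{The weighted spectral gap for free Burnside groups}

\subsection{Geodesics without a common edge}

\begin{prop}\label{cover}
Let $U$ and $V$ be geodesic segments in the Cayley graph of $G$ with no common edge. Put $d_-=d(U^-,V^-)$ and $d_+=d(U^+,V^+)$. Then $U$ contains nearly periodic subsegments, pairwise without common edges, which cover all but at most
$$3(d_-+d_+)+30\eta|U|$$
of its edges.
\end{prop}

\begin{proof}
We argue by induction on $|U|+|V|$. Choose geodesics $X$ from $V^-$ to $U^-$ and $Y$ from $U^+$ to $V^+$, and consider the closed path $XUYV^{-1}$.

If its label is freely trivial, it crosses every edge equally often in the two directions. Each edge of $U$ then lies on $X$ or $Y$. So $|U|\le d_-+d_+$, and no subsegment is needed.

Otherwise, Lemma \ref{quad} gives a number $N$ and subsegments $x,u,y,v$ of $X,U,Y,V$, some of which may be absent. We orient them like $X,U,Y,V$, and we give length zero to the absent ones. Along the closed path, their endpoints come in the order
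$$x^-,\ x^+,\ u^-,\ u^+,\ y^-,\ y^+,\ v^+,\ v^- .$$
By Lemma \ref{quad}(b), the last endpoint of each present segment is within $\eta N$ of the first endpoint of the next present one.

\smallskip
\emph{Case 1: $|x|+|y|<N/4$.} By Lemma \ref{quad}(a), both $|u|$ and $|v|$ are at least $(1-\eta-0.25-0.51)N\ge N/5$. So $u$ and $v$ are present and $u$ is nearly periodic. We select $u$.

Consider $U_1=[U^-,u^-]$. If $x$ is present, then $|U_1|\le d_-+\eta N$, and we leave $U_1$ uncovered. If $x$ is absent, then $d(u^-,v^-)\le\eta N$, and we apply the induction hypothesis to $U_1$ and $[V^-,v^-]$. In both cases, at most $3(d_-+\eta N)+30\eta|U_1|$ edges of $U_1$ stay uncovered. We treat $[u^+,U^+]$ in the same way, using $y$. The total number of uncovered edges is at most
$$3(d_-+d_+)+6\eta N+30\eta(|U|-|u|).$$
This is enough, because $30\eta|u|\ge6\eta N$.

\smallskip
\emph{Case 2: $|x|+|y|\ge N/4$, and both $x$ and $y$ are present.} Here $N\le4(d_-+d_+)$, and
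$$|U|\le(d_--|x|)+|u|+(d_+-|y|)+2\eta N\le d_-+d_++0.27N\le3(d_-+d_+).$$
No subsegment is needed.

\smallskip
\emph{Case 3: $|x|+|y|\ge N/4$, and only one of $x,y$ is present.} The two possibilities are symmetric, so assume that $y$ is absent. Then $N/4\le|x|\le d_-$. Let $U'=[u^+,U^+]$ if $u$ is present, and $U'=U$ otherwise. Define $V'$ from $v$ in the same way. Lemma \ref{quad}(a) gives $|u|+|v|>0$, so the induction hypothesis applies to $U'$ and $V'$.

Let $d'$ be the distance between the initial vertices of $U'$ and $V'$, and let $l=|U|-|U'|$. We leave the first $l$ edges of $U$ uncovered. It suffices to check that $l+3d'\le3d_-$.
\begin{itemize}
\item Suppose that $u$ and $v$ are present. Then $d'\le\eta N$ and
$$l\le(d_--|x|)+\eta N+|u|\le d_-+0.27N.$$
Hence $l+3d'\le d_-+0.28N\le3d_-$.
\item Suppose that $v$ is absent. Then $d(u^+,x^-)\le\eta N$. Put $D=d(x^-,U^-)\ge N/4$. We have $l\le D+\eta N$ and $d'\le d_--D+\eta N$. Hence $l+3d'\le3d_--2D+4\eta N\le3d_-$.
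\item Suppose that $u$ is absent. Then $l=0$ and $d(x^+,v^+)\le\eta N$. Hence $d'\le d_--|x|+\eta N\le d_-$.
\end{itemize}
This finishes the induction.
\end{proof}

\subsection{The number of obstructions}

For $k\ge1$, consider the geodesics $U$ with $|U|\le k$ for which some geodesic $V$ has no edge in common with $U$ and satisfies
$$d(U^-,V^-)+d(U^+,V^+)\le4\eta k .$$
Let $E_k\subset G$ be the set of elements represented by the labels of these geodesics $U$.

We now choose the constants. Given $0<\varepsilon<1$, put
$$\delta=\varepsilon/32,\qquad r=q^{-\varepsilon/4}.$$
Fix $\eta\le10^{-3}$ with $H(47\eta)+116\eta\le\delta$, where $H(\alpha)=-\alpha\log\alpha-(1-\alpha)\log(1-\alpha)$. In the rest of the paper, ``$n$ large'' means that $n$ is odd and exceeds a bound depending only on $\varepsilon$.

\begin{lem}\label{Ek}
For $n$ large, $|E_k|\le q^{\delta k}$ for all $k\ge1$.
\end{lem}

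\begin{proof}
There are at most $2(2m)^j$ words of length at most $j$. By Definition \ref{np}, the labels of nearly periodic segments of length $\ell$ therefore represent at most $8(5\ell+1)(2m)^{15\eta\ell}$ elements of $G$. Since $\ell\ge n/5$, this is at most $(2m)^{16\eta\ell}$ for $n$ large.

Let $U$ be as in the definition of $E_k$. Proposition \ref{cover} cuts $U$ into at most $42\eta k$ single edges and at most $5k/n\le5\eta k$ nearly periodic segments. The positions of the terminal vertices of the pieces form a subset of $\{1,\dots,k\}$ with at most $47\eta k$ elements. There are at most $e^{H(47\eta)k}$ such subsets. Once the subset is fixed, the product of the pieces takes at most $(2m)^{42\eta k+16\eta k}$ values in $G$. The lemma follows from $e<q$ and $2m\le q^2$.
\end{proof}

\begin{prop}\label{few}
For $n$ large and every $k$, there are at most $q^{2\delta k}$ obstructions of length $k$.
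\end{prop}

\begin{proof}
Let $w$ be an obstruction of length $k$, and let $v$ be its normal form. By Lemma \ref{short}, $k>n/2$. Draw the paths labelled $w$ and $v$ from the identity.

Suppose that an interior vertex of the first path lies on the second. Then $w=w_1w_2$ and $v=v_1v_2$, with $w_1,w_2$ nonempty and $w_i=_Gv_i$. All four factors are normal forms, so $w=v$. This is a contradiction.

Let $w'$ be $w$ without its last letter. It is a normal form, and we have just seen that its path has no edge in common with that of $v$. The two paths start at the same vertex and end at distance $1\le4\eta k$. So $w'$ is the normal form of an element of $E_k$. This leaves at most $2m\,q^{\delta k}$ choices for $w$, and $2m\le q^{\delta k}$ for $n$ large.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{gap}
For $n$ large, there is $\rho$ satisfying \eqref{adm} such that $L(\F')$ has the WSG property with $(r,\rho)$ for every $\F'\subset\F$.
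\end{thm}

\begin{proof}
Let $s\to t$ in $L(\F')$. Then $st$ ends with some $f\in\F'$, and $|t|<|f|\le|s|+|t|$. The word $t$ is determined by $f$ and $|t|$, and
$$r^{|t|}\omega(t)\omega(s)^{-1}=r^{(|s|+|t|)/2}\le r^{|f|/2}.$$
By Lemma \ref{short} and Proposition \ref{few}, the sum in \eqref{wsg} is at most
$$\sum_{f\in\F}|f|\,r^{|f|/2}\le\sum_{k>n/2}k\,q^{-\varepsilon k/16}=:\rho .$$
If $\varepsilon n\ge32$, then $m\rho\le\sum_{k>n/2}k\,3^{1-\varepsilon k/16}$, which tends to $0$ as $n\to\infty$. On the other hand, $1-r\ge1-3^{-\varepsilon/4}$ and $qr\ge3^{3/4}>2$. Thus \eqref{adm} holds for $n$ large.
\end{proof}

\section{Effective counting of elements and conjugacy classes}

We keep the constants of Section 4 and assume that $n$ is large. By Theorem \ref{gap}, the results of Section 3 apply to $L(\F')$ for every $\F'\subset\F$.

\subsection{Spheres and the growth rate}

\begin{proof}[Proof of Theorem \ref{main}(1) and (2)]
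Part (1) is Proposition \ref{pole} for $L_G$, since $r^{-k}\le q^{\varepsilon k}$. In particular, $\lambda=\lambda_{L_G}\ge q/1.01$.

By Lemma \ref{short}, the language $L_0$ of Example \ref{freeprod} is defined by a subset of $\F$, and it has the same words of length at most $(1-\eta)n$ as $L_G$. The formula for $S_0$ shows that $\lambda_0=\lambda_{L_0}$ satisfies
$$\lambda_0=q-(q-1)\lambda_0^{-h}.$$
As $\lambda_0\ge2$, we get $\lambda_0/q\ge1-2^{-h}$, so $(q/\lambda_0)^n\le2$ for $n$ large. The same equation then gives $\lambda_0/q\ge1-2q^{-h}$, and so $(q/\lambda_0)^h=1+O(nq^{-h})$. Hence
$$\lambda_0=q-(q-1)q^{-h}+O(nq^{2-n}),$$
with an absolute implied constant. By Lemma \ref{compare},
$$|\lambda-\lambda_0|\le q(\lambda_0r)^{-(1-\eta)n}\le2q^{1-(1-\varepsilon/2)n}.$$
For $n$ large, the sum of the two errors is at most $q^{-(1-\varepsilon)n}$. This proves (2).
\end{proof}

\subsection{Cyclically normal words}

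Call a word \emph{cyclically normal} if all its cyclic shifts lie in $L_G$. Let $\mathcal N(k)$ be the number of cyclically normal words of length $k$, counted up to cyclic shift. From here on, $k\ge2$ and implied constants do not depend on $k$.

\begin{prop}\label{necklace}
We have $\mathcal N(k)=\lambda^k/k+O(q^{k/2})$.
\end{prop}

\begin{proof}
Let $\F_k$ be the set of obstructions of length at most $k$, and let $\lambda_k\ge\lambda$ be the growth rate of $L(\F_k)$. A word $w$ of length $k$ is cyclically normal if and only if $ww\in L(\F_k)$. By Propositions \ref{trace} and \ref{few}, the number of these words is
$$\lambda_k^k+O(k^2q^{2\delta k}r^{-k})=\lambda_k^k+O(q^{k/2}).$$
By Lemma \ref{compare},
$$0\le\lambda_k^k-\lambda^k\le k\lambda_k^{k-1}\cdot q(\lambda_kr)^{-k}\le2kr^{-k}.$$
Only $O(q^{k/2})$ reduced words of length $k$ are proper powers, and every other word has $k$ distinct cyclic shifts. The proposition follows.
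\end{proof}

A conjugacy class might contain several cyclically normal words which are not shifts of each other, or it might contain none. The next two lemmas show that both events are rare.

\begin{lem}\label{lower}
We have $c(k)\ge\mathcal N(k)-q^{\delta k}$.
\end{lem}

\begin{proof}
Let $w$ be a cyclically normal word of length $k$, none of whose cyclic shifts represents an element of $E_k$. By Lemma \ref{Ek}, this condition excludes at most $q^{\delta k}$ words up to cyclic shift.

Let $v$ be a word conjugate to $w$ in $G$, such that $|v|\le k$ and all cyclic shifts of $v$ are geodesic. We claim that some cyclic shift of $v$ is equal in $G$ to a cyclic shift of $w$. By Theorem \ref{olsh}(d), after shifting both words we have $wb=_Gbv$ for some word $b$ with $|b|\le2\eta k$. Let $U$ be the path labelled $w$ from the identity, and let $V$ be the path labelled $v$ from $b$. Their initial vertices are within $2\eta k$ of each other, and so are their terminal vertices. Since $w$ does not represent an element of $E_k$, the two paths meet. Thus $w=w_1w_2$ and $v=v_1v_2$ with $w_1=_Gbv_1$. Then
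$$w_2w_1=_Gw_1^{-1}ww_1=_Gv_1^{-1}vv_1=_Gv_2v_1,$$
which proves the claim.

Taking for $v$ a shortest word in the conjugacy class of $w$, we see that this class has length $k$. Taking for $v$ a cyclically normal word of length $k$ in the class, we see from the uniqueness of normal forms that $v$ is a cyclic shift of $w$. So the words $w$ under consideration, up to cyclic shift, lie in distinct classes of length $k$.
\end{proof}

\begin{lem}\label{upper}
We have $c(k)\le\mathcal N(k)+O(k^3q^{(1/2+3\delta)k})$.
\end{lem}

\begin{proof}
We count the classes of length $k$ which contain no cyclically normal word of length $k$. In such a class, choose $w\in L_G$ of length $k$, and write $w=w_1w_2$ with $|w_1|=\lfloor k/2\rfloor$. The word $u=w_2w_1$ is geodesic, so its normal form $v$ has length $k$. Let $p$ be the longest common prefix of $w_2$ and $v$, and let $p'$ be the longest common suffix of $w_1$ and $v$. Then
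$$u=p\,b\,p',\qquad v=p\,b'p',\qquad b=_Gb',\qquad |p|,|p'|\le\lceil k/2\rceil .$$

We first show that $b'$ represents an element of $E_k$. Draw the geodesics labelled $u$ and $v$ from the identity, and suppose that they share a vertex at distance $i$ from it. If $i\le|w_2|$, their prefixes of length $i$ are normal forms of the same element, so $i\le|p|$. If $i\ge|w_2|$, the same argument for suffixes gives $k-i\le|p'|$. Every edge of $u$ lies in $w_2$ or in $w_1$, so a common edge of the two geodesics lies in $p$ or in $p'$. Hence the subpaths labelled $b$ and $b'$ have the same endpoints and no common edge, as required.

The word $v$ is cyclically reduced, because it is shortest in its class, and it is not cyclically normal. So some cyclic shift of $v$ contains an obstruction $f$, with $|f|\le k$. Since $v\in L_G$, we have $f=f_1f_2$, where $f_1$ is a suffix and $f_2$ is a prefix of $v$. The word $p'p$ is a factor of $w\in L_G$, so it does not contain $f$. Therefore $|f_1|>|p'|$ or $|f_2|>|p|$. In either case, one of $p,p'$ is a factor of $f$.

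By Proposition \ref{few}, there are $O(k^3q^{2\delta k})$ choices for that one of $p,p'$. There are $O(q^{k/2})$ choices for the other, and at most $q^{\delta k}$ choices for the element represented by $b'$. These data determine the class.
\end{proof}

\subsection{Conjugacy classes and consequences}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Combine Proposition \ref{necklace} with Lemmas \ref{lower} and \ref{upper}, and use $3\delta<\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\varepsilon=1/4$, and recall that $\lambda\ge q/1.01>q^{3/4}$. Theorem \ref{main}(1) gives $\sigma(k)\sim C\lambda^k$, so the growth is purely exponential. It also gives
$$\left|\frac{\sigma(k+1)}{\sigma(k)}-\lambda\right|\le\frac{6q^{1+k/4}}{\sigma(k)},$$
and the right side tends to $0$. The word problem of $G$ is solvable (\cite{Ad}), so both the ratio and the error bound can be computed. Hence $\lambda$ is computable.

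By Theorem \ref{main}(3), the function $\sum c(k)z^k+\log(1-\lambda z)$ extends holomorphically to the disc $|z|<q^{-3/4}$, which contains $1/\lambda$. The conjugacy growth series thus has a logarithmic singularity at $1/\lambda$. An algebraic function has a Puiseux expansion at every point, so the series is transcendental.
\end{proof}

\end{document}
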